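\documentclass[reqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Decomposing the complete bipartite graph into copies of any given large tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a tree with $n$ edges. Graham and H\"aggkvist conjectured in the 1980s that the edges of $K_{n,n}$ can be partitioned into $n$ copies of $T$. This is the bipartite counterpart of Ringel's conjecture. We prove it for all sufficiently large $n$, with no restriction on the degrees of $T$. If a positive proportion of the vertices of $T$ are not leaves, the decomposition can be taken to be cyclic.

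The proof uses absorption along a sparse template, as in the work of Han, Kohayakawa, Morris and Person on $2$-factors in pseudorandom graphs. We combine this with a rounding argument that tolerates vertices of linear degree and with a recursion that removes leaves.
\end{abstract}

\maketitle

\section{Introduction}

A graph $T$ \emph{decomposes} a graph $G$ if the edges of $G$ can be partitioned into copies of $T$. Such problems are especially delicate when the order of $T$ is comparable to that of $G$. The best known example is the conjecture of Ringel~\cite{Ringel} from 1963 that every tree with $n$ edges decomposes $K_{2n+1}$. It was proved for large trees of bounded degree by Joos, Kim, K\"uhn and Osthus~\cite{JKKO}. It was then proved for all large trees by Montgomery, Pokrovskiy and Sudakov~\cite{MPS} and, independently, by Keevash and Staden~\cite{KS}.

Graham and H\"aggkvist (see~\cite{Hag}) proposed that a tree with $n$ edges decomposes every $2n$-regular graph and every $n$-regular bipartite graph. The smallest host of the first kind gives Ringel's conjecture. The smallest host of the second kind gives the following problem.

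\begin{conjecture}[Graham and H\"aggkvist]\label{conj}
Every tree with $n$ edges decomposes $K_{n,n}$.
\end{conjecture}

The conjecture holds for trees with an $\alpha$-valuation in the sense of Rosa~\cite{Rosa}, such as caterpillars. Further families were treated by Llad\'o and L\'opez~\cite{LL} and by C\'amara, Llad\'o and Moragas~\cite{CLM}. Other results enlarge the host. H\"aggkvist~\cite{Hag} showed that a tree with $n$ edges and at least $(n+1)/2$ leaves decomposes $K_{2n,2n}$, and Drmota and Llad\'o~\cite{DL} showed that almost every tree with $n$ edges decomposes $K_{2n,2n}$.

The solutions of Ringel's conjecture do not cover $K_{n,n}$. The proof in~\cite{MPS} works with a particular colouring of $K_{2n+1}$, and the quasirandomness condition in~\cite{KS} excludes bipartite hosts. There is also a new difficulty: a copy of $T$ misses about half of the vertices of $K_{2n+1}$, but it may fill nearly a whole side of $K_{n,n}$. A preprint of Chalise, Clark and Gnang~\cite{CCG} claims Conjecture~\ref{conj}, together with the graceful tree conjecture, by a polynomial method. We know of no verification of that argument, later work continues to treat the graceful tree conjecture as open (see~\cite{LPW}), and we use nothing from~\cite{CCG}.

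Our main result settles Conjecture~\ref{conj} for large $n$.

\begin{theorem}\label{thm:main}
There is $n_0$ such that every tree with $n\ge n_0$ edges decomposes $K_{n,n}$.
\end{theorem}

It follows that every large tree with $n$ edges decomposes $K_{rn,sn}$ for all $r,s\ge1$. It also decomposes $K_{2rn+1}$ for all $r\ge1$. Indeed, this graph is an edge-disjoint union of copies of $K_{2n,2n}$ and of $r$ copies of $K_{2n+1}$ through a common vertex, and~\cite{MPS} applies to the latter.

For trees with linearly many non-leaves, and so for almost all trees, our decomposition consists of the cyclic shifts of a single copy (Theorem~\ref{thm:cyclic}). The closest earlier result of this kind that we know is due to M\"uyesser and Pokrovskiy~\cite{MP}, who proved that large trees of bounded degree are harmonious. A harmonious labelling of a tree repeats one label, and it gives a cyclic decomposition of $K_{n,n}$ if the repeated label occurs on opposite sides of the tree.

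\subsection{Proof method}

Following the approach that goes back to Rosa~\cite{Rosa}, we label the vertices of $T$ by elements of $\ZZ_n$ so that the sums along the edges, called colours, are distinct. Every colour must then be used, and we achieve this by the absorption method of R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS}.

Our absorbing structure is modelled on that of Han, Kohayakawa, Morris and Person~\cite{HKMP}. They arrange small gadgets along a \emph{sparse template}, a robustly matchable bipartite graph introduced by Montgomery~\cite{Mont}. The gadgets are built into long cycles at the start, and a matching in the template decides only at the end which vertex each gadget takes. Our gadgets are leaves and short paths of $T$, and what they take is a colour. Templates and colour-switching paths were used to absorb colours in~\cite{MPS}, and our gadgets owe much to that paper as well.

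Two further ingredients are needed. First, the rest of the tree must use almost all of the remaining colours. We construct a fractional solution and round it. Vertices of linear degree create large codegrees, which prevent a direct use of the nibble. We give these vertices small labels, which confines the large codegrees to cells of bounded size, and we choose a random matching in each cell before rounding. Letzter, Pokrovskiy and Williams~\cite{LPW} also treat the vertices of high degree together, and the use of a random matching to deal with large codegrees goes back to Kahn and Kayll~\cite{KK}.

Second, if nearly all vertices are leaves, there are too few gadgets. In this case we give up cyclic symmetry. We cut $K_{n,n}$ into blocks, decompose the diagonal blocks into trees with fewer leaves, and restore the missing leaves in the other blocks by K\H onig's theorem. This step is in the spirit of the results on trees with many leaves in~\cite{Hag,LL}.

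\section{Proof of Theorem~\ref{thm:main}}

Let $T$ be a tree with $n$ edges. We call its bipartition classes $A$ and $B$ its \emph{sides}, and we write $X$ and $Y$ for the sides of $K_{n,n}$. By a \emph{decomposition} for $T$ we mean $n$ edge-disjoint embeddings $\varphi_1,\dots,\varphi_n$ of $T$ into $K_{n,n}$, each mapping $A$ into $X$ and $B$ into $Y$. It is \emph{balanced on} $W\subseteq V(T)$ if $\varphi_1(v),\dots,\varphi_n(v)$ are distinct for every $v\in W$.

Given $U\subseteq V(T)$ and $f\colon U\to\ZZ_n$, we call $f(v)$ the \emph{label} of $v$ and $f(u)+f(v)$ the \emph{colour} of an edge $uv$ of $T[U]$. We say that $f$ is a \emph{rainbow labelling} of $U$ if it is injective on $U\cap A$ and on $U\cap B$, and the edges of $T[U]$ have distinct colours.

A rainbow labelling $f$ of the whole tree gives a decomposition that is balanced on $V(T)$. To see this, identify $X$ and $Y$ with $\ZZ_n$, and let $\varphi_t$ be $f+t$ on $A$ and $f-t$ on $B$. The images of the edge of colour $c$ are exactly the pairs $(x,y)$ with $x+y=c$.

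A \emph{core} of $T$ is a set $W$ inducing a subtree such that every vertex outside $W$ is a leaf with its neighbour in $W$. These vertices are the \emph{outer leaves}. Fix an order of the outer leaves in $A$ and an order of those in $B$. A \emph{trimming} of $T$ is a tree obtained by deleting an initial segment, possibly empty, of each order. It inherits the core and the orders, and its trimmings are trimmings of $T$. Finally, put $N(w):=(w+1)^w+40w$.

We deduce the main result from three theorems.

\begin{theorem}\label{thm:cyclic}
For every $\gamma>0$ there is $n_1$ such that every tree with $n\ge n_1$ edges and at least $\gamma n$ non-leaves has a rainbow labelling in $\ZZ_n$.
\end{theorem}

\begin{theorem}\label{thm:stars}
Let $T$ be a tree with $n$ edges and a core $W$, where $n\ge N(|W|)$. If at most one vertex of each side is adjacent to outer leaves, then $T$ has a rainbow labelling in $\ZZ_n$.
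\end{theorem}

\begin{theorem}\label{thm:split}
Let $T$ be a tree with $n\ge40$ edges and a core $W$, where $|W|\le n/20$, and fix orders of the outer leaves. If every trimming $T'$ with $n/6\le e(T')<n$ has a decomposition balanced on $W$, then so does $T$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n_1\ge40$ be given by Theorem~\ref{thm:cyclic} for $\gamma=1/40$. Let $T$ have $n$ edges and $m$ non-leaves, where $n$ is large.

Suppose first that $m>n_1$. Let $W$ consist of the non-leaves, together with one leaf neighbour of each non-leaf that has one. Order the outer leaves arbitrarily. Then $|W|\le2m$, and every non-leaf has at least two neighbours in $W$. Thus every trimming $T'$ has $m$ non-leaves and at least $n_1$ edges. We show by induction on $e(T')$ that $T'$ has a decomposition balanced on $W$. If $|W|\le e(T')/20$, this follows from Theorem~\ref{thm:split}. Otherwise $m\ge e(T')/40$, and Theorem~\ref{thm:cyclic} applies.

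Now suppose that $m\le n_1$. Start with the set $W$ of non-leaves. While some vertex has at least one but fewer than $6N(|W|)$ outer leaves, add these leaves to $W$. There are at most $n_1$ steps, so the final size of $W$ is bounded by an absolute constant. We may therefore assume that $n\ge N:=N(|W|)$. In each side that has a vertex adjacent to outer leaves, choose one such vertex and put its outer leaves last in their order. There are at least $6N$ of them.

We show by induction that every trimming $T'$ with $e(T')\ge N$ has a decomposition balanced on $W$. If $e(T')\le6N$, then only the chosen vertices still have outer leaves, and Theorem~\ref{thm:stars} applies. If $e(T')>6N$, we use Theorem~\ref{thm:split} and the induction hypothesis.

In both cases $T$ is one of the trimmings considered.
\end{proof}

\subsection{Structure of the paper}
Section~\ref{sec:aux} contains the tools for Theorem~\ref{thm:cyclic}, which is proved in Section~\ref{sec:cyclic}. The short proofs of Theorems~\ref{thm:stars} and~\ref{thm:split} follow in Sections~\ref{sec:stars} and~\ref{sec:split}. We end with some open questions.

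A \emph{class} is a coset of $2\ZZ_n$ in $\ZZ_n$. Thus there is one class if $n$ is odd, and there are two classes, even and odd, if $n$ is even. Processing vertices of a rooted tree \emph{downwards} means treating ancestors before descendants. Throughout, $k\ge2$ is the absolute constant from Lemma~\ref{lem:template}.

\section{Auxiliary results}\label{sec:aux}

\subsection{Simple statements about trees}

In this subsection $T$ is a rooted tree with $n$ vertices. For $S\subseteq V(T)$ containing the root, we call the components of $T-S$ \emph{pieces}. The \emph{top} of a piece is its vertex nearest to the root, and the parent of the top is the \emph{anchor} of the piece. An \emph{exit edge} joins a vertex of a piece to a child in $S$. There are at most $|S|$ exit edges.

We call $S$ a \emph{$K$-separator} if every piece has at most $K$ vertices and at most one exit edge, and no top has a child in $S$. In that case every vertex outside $S$ has at most one neighbour in $S$.

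\begin{fact}\label{fact:sep}
For every $K\in\NN$ there is a $K$-separator of size at most $4(n/K+1)$.
\end{fact}

\begin{proof}
Repeatedly choose a deepest vertex whose remaining subtree has more than $K$ vertices, put it in $S$, and discard that subtree. Then add the root. Now $|S|\le n/K+1$ and all pieces have at most $K$ vertices.

Let $T_1$ be the union of the paths from the root to $S$. Add to $S$ all vertices with at least two children in $T_1$, which at most doubles $|S|$. Each piece now meets $T_1$ in a downward path or not at all, so it has at most one exit edge. Finally, add every top that has a child in $S$. This again at most doubles $|S|$, and the new pieces have no exit edges.
\end{proof}

A \emph{slot} is a downward path $v_0v_1\dots v_\ell$ of one of two kinds. In a \emph{short} slot, $\ell=1$ and $v_1$ has no child. In a \emph{long} slot, $\ell=2k+1$ and each of $v_1,\dots,v_{2k}$ has exactly one child. Given a separator $S$, a slot is \emph{clean} if none of its vertices lies in $S$ or has a child in $S$.

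\begin{fact}\label{fact:slots}
If at least $\gamma n$ vertices of $T$ have a child, then $T$ has at least $2\beta n$ vertex-disjoint slots, where $\beta=\gamma/(20k+20)$.
\end{fact}

\begin{proof}
Suppose that exactly $s$ vertices have a childless child. They give $s$ disjoint short slots, so assume $s<2\beta n$. Let $T'$ be the subtree of vertices that have a child. Its childless vertices are among these $s$ vertices, so at most $s$ vertices have two or more children in $T'$. Delete the vertices of both kinds from $T'$. Every remaining vertex has exactly one child in $T$. The remaining vertices form at most $2s$ downward paths, as each path ends at the parent of a deleted vertex. These paths contain at least
\[
\frac{\gamma n-2s}{2k+2}-2s\ge10\beta n-4s\ge2\beta n
\]
disjoint long slots.
\end{proof}

\begin{fact}\label{fact:hubs}
If $H\subseteq S\subseteq V(T)$ and $|S|<n/4$, then there is a rainbow labelling $f\colon S\to\ZZ_n$ with $f(H)\subseteq\{0,\dots,4|H|\}$.
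\end{fact}

\begin{proof}
Starting from $S_0=H$, repeatedly add a vertex of $S$ that has at least two children in $S_0$. Each step reduces the number of components of $T[S_0]$, so finally $|S_0|\le2|H|$. Label $S_0$ downwards. Each vertex has at most one labelled neighbour, so at most $2|S_0|$ values are forbidden, and we can use a label in $\{0,\dots,4|H|\}$. Then label $S\setminus S_0$ downwards. Each vertex has at most two labelled neighbours, and their labels are distinct. Hence at most $3|S|<n$ values are forbidden.
\end{proof}

\subsection{A reservoir of labels and colours}

\begin{lemma}\label{lem:res}
Let $0<\rho<1$, let $n$ be large, and let $E_1,E_2\subseteq\ZZ_n$ have size at most $\rho^4n/100$. There are sets $\Lambda\subseteq\ZZ_n\setminus E_1$ and $Z\subseteq\ZZ_n\setminus E_2$, each of size at most $2\rho n$, such that the following hold for every class $Q$.
\begin{enumerate}[label=$(\roman*)$]
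\item $|Z\cap Q|\ge\rho n/4$.
\item For all $a,a',c\in\ZZ_n$, at least $\rho^4n/5$ elements $y\in Q$ satisfy $y,c-y\in\Lambda$ and $y+a,y+a'\in Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put each element of $\ZZ_n$ in $\Lambda$ with probability $\rho$ and in $Z$ with probability $\rho$, all independently. Each count in $(ii)$ has mean at least $\rho^4n/2$, and changing one choice changes it by at most $2$. By McDiarmid's inequality~\cite{McD} and a union bound, with high probability all these counts are at least $\rho^4n/4$, both sets have size at most $2\rho n$, and $|Z\cap Q|\ge\rho n/3$ for each $Q$. Deleting $E_1$ from $\Lambda$ and $E_2$ from $Z$ reduces each count by at most $\rho^4n/25$.
\end{proof}

\subsection{A coupling lemma}

The next lemma lets us avoid a few pairs without changing two given marginals.

\begin{lemma}\label{lem:coupling}
Let $\nu$ and $\kappa$ be probability distributions on $\ZZ_n$, and let $0<\theta\le1/6$. Suppose that some pairs $(x,c)$ are called bad, and that
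\[
\kappa(\{c:(x,c)\text{ is bad}\})\le\theta\ \text{ for all }x,\qquad
\nu(\{x:(x,c)\text{ is bad}\})\le\theta\ \text{ for all }c.
\]
Then there is a distribution $\pi$ with marginals $\nu$ and $\kappa$ that vanishes on the bad pairs and satisfies $\pi(x,c)\le(1+4\theta)\nu(x)\kappa(c)$ everywhere.
\end{lemma}

\begin{proof}
Let $\omega(x,c)=\nu(x)\kappa(c)$. For a bad pair $(x,c)$, let $G_{x,c}$ be the set of pairs $(x',c')$ such that none of $(x',c)$, $(x,c')$, $(x',c')$ is bad. Then $\omega(G_{x,c})\ge1-3\theta\ge1/2$. Simultaneously for all bad $(x,c)$ and all $(x',c')\in G_{x,c}$, subtract
\[
\omega(x,c)\,\omega(x',c')/\omega(G_{x,c})
\]
from the masses of $(x,c)$ and $(x',c')$, and add it to the masses of $(x,c')$ and $(x',c)$. This preserves the marginals and removes all mass from the bad pairs. Any other pair loses at most a $2\theta$ fraction of its original mass. It gains at most a $2\theta$ fraction in each of the roles $(x,c')$ and $(x',c)$.
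\end{proof}

\subsection{Rounding fractional matchings}

Our hypergraphs have nonempty edges, which may be repeated. A \emph{fractional matching} of $\cH$ is a nonnegative weighting $w$ of the edges in which the edges at any vertex have total weight at most $1$. We write $w(\cH)$ for the total weight. The \emph{codegree} of two distinct vertices is the total weight of the edges containing both. We use Kahn's form of the Frankl--R\"odl--Pippenger theorem.

\begin{theorem}[Kahn~\cite{Kahn}]\label{thm:kahn}
For all $r\in\NN$ and $\xi>0$ there is $\eta>0$ such that the following holds. If $\cH$ has edges of size at most $r$ and a fractional matching $w$ with all codegrees at most $\eta$, then $\cH$ has a matching with at least $(1-\xi)w(\cH)$ edges.
\end{theorem}

We need a version that allows some large codegrees; compare~\cite{KK}.

\begin{lemma}\label{lem:round}
For all $r,b\in\NN$ and $0<\xi<1$ there is $\eta>0$ such that the following holds. Let $\cH$ be a hypergraph on $V$ with edges of size at most $r$. Suppose that each vertex has one of two types, that $V$ is partitioned into cells of size at most $b$, and that every edge contains at most one vertex of each type from each cell. Let $w$ be a fractional matching in which vertices from different cells have codegree at most $\eta$. Then $\cH$ has a matching with at least $w(\cH)-\xi|V|$ edges.
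\end{lemma}

\begin{proof}
The \emph{traces} of an edge are its nonempty intersections with cells. At most $b|V|$ sets occur as traces. Let $p(\sigma)$ be the total weight of the edges that have $\sigma$ as a trace. Regard a trace of size one as a pair by adding a new private vertex. Then, in each cell, $p$ is a fractional matching of a bipartite graph, and hence a convex combination of matchings. So we can choose, independently in each cell, a random family of disjoint traces that contains each $\sigma$ with probability $p(\sigma)$.

Put $\alpha=\xi/(4b)$ and discard all edges that have a trace $\sigma$ with $p(\sigma)<\alpha$. Their weight is at most $\xi|V|/4$. For a remaining edge $e$, let
\[
w'(e)=w(e)\prod_{\sigma\text{ trace of }e}\frac{\mathbf 1[\sigma\text{ is chosen}]}{p(\sigma)}.
\]
Then $w'(e)$ has mean $w(e)$ and is at most $\alpha^{-r}w(e)$. Let $M_\sigma$ be the sum of $w'(e)$ over the remaining edges with trace $\sigma$. It vanishes unless $\sigma$ is chosen.

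Condition on $\sigma$ being chosen. The mean of $M_\sigma$ is then at most $1$. Two of its terms are independent unless the two edges meet a common cell other than that of $\sigma$. For a given $e$, the edges $e'$ for which this happens have total $w$-weight at most $rb\eta$. So the variance of $M_\sigma$ is at most $\alpha^{-2r}rb\eta$. For small $\eta$ it follows that
\[
\mathbb E\sum_\sigma\max\{M_\sigma-1,0\}\le b|V|\alpha^{-r}\sqrt{rb\eta}\le\xi|V|/4 .
\]
Decrease the weights $w'$ until every $M_\sigma$ is at most $1$, at a total cost of at most the sum above. For some outcome the weight left is at least $w(\cH)-\xi|V|/2$.

Now view each edge of positive weight as the set of its traces. We have a fractional matching on the chosen traces with codegrees at most $\alpha^{-r}\eta$. As $w(\cH)\le|V|$, Theorem~\ref{thm:kahn} with $\xi/2$ gives a matching with at least $w(\cH)-\xi|V|$ edges. The chosen traces are disjoint, so this is a matching of $\cH$.
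\end{proof}

\subsection{A sparse template}

The following lemma is due to Montgomery~\cite{Mont}. An explicit construction is given in~\cite[Section~3.4]{HKMP}.

\begin{lemma}\label{lem:template}
There is a constant $k$ such that, for every large $m$, there is a bipartite graph of maximum degree at most $k$ with the following properties. Its parts are $I$ and $J_1\mathbin{\dot\cup}J_2$, where $|I|=3m$ and $|J_1|=|J_2|=2m$. It has a perfect matching after the deletion of any $m$ vertices of $J_1$.
\end{lemma}

\begin{corollary}\label{cor:template}
There is $s_0$ such that, for all integers $s\ge s_0$ and $0\le t\le s/2$, there is a bipartite graph with parts $I$ and $J_1\mathbin{\dot\cup}J_2$ as follows. We have $|J_1|=s$, $|J_2|\le2s$ and $|I|\le3s$, every vertex of $I$ has degree exactly $k$, and there is a perfect matching after the deletion of any $t$ vertices of $J_1$.
\end{corollary}

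\begin{proof}
Apply Lemma~\ref{lem:template} with $m=s-t$ and delete $m-t$ vertices of $J_1$. Then add edges until every vertex of $I$ has degree $k$.
\end{proof}

\section{Proof of Theorem~\ref{thm:cyclic}}\label{sec:cyclic}

In the next two lemmas, $T$ is a rooted tree with $n$ vertices, $S$ is a $K$-separator, and $f\colon S\to\ZZ_n$ is a rainbow labelling. For a family $\cP$ of pieces, $V(\cP)$ denotes the union of their vertex sets.

We begin with the absorbing structure. It can release any subset of the reservoir $Z$ that has the right size in each class.

\begin{lemma}\label{lem:absorb}
Let $n$ be large and $\mu\le1/(10k^3)$. Let $\Lambda$ be a set of labels and $Z$ a set of colours, none of them used by $f$. For each class $Q$, suppose that $|Z\cap Q|\ge s_0$, and let $0\le t_Q\le|Z\cap Q|/2$ be an integer. Let $\cA$ be a family of pieces containing at least $3|Z|$ disjoint clean slots. Put $U=S\cup V(\cA)$, and suppose that $|U|,|\Lambda|\le\mu n$.

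Then there are sets $F_0\subseteq\ZZ_n\setminus\Lambda$ and $C_0\supseteq Z$, with $|F_0|\le k\mu n$ and $|C_0|\le2\mu n$, such that the following holds. Whenever $Z'\subseteq Z$ satisfies $|Z'\cap Q|=t_Q$ for all $Q$, the map $f$ extends to a rainbow labelling $U\to F_0$ whose set of colours is exactly $C_0\setminus Z'$.
\end{lemma}

\begin{proof}
We maintain sets of \emph{busy} labels and colours. Initially these are $\Lambda$, $Z$ and the labels and colours used by $f$. For each class $Q$, take the template from Corollary~\ref{cor:template} with $J_1=Z\cap Q$ and $t=t_Q$. Identify its set $J_2$ with colours of $Q$ that are not busy, and make them busy. Assign a different slot to each vertex in the parts $I$ of the templates. The $k$ neighbours $z_1,\dots,z_k$ of that vertex are the \emph{options} of the slot. They are distinct colours of one class.

We process $V(\cA)$ downwards, treating an assigned slot in one step when we reach its first vertex. Every label or colour that we use or set aside becomes busy. Each vertex will account for at most $k$ labels, and each edge for at most one further colour. So there are never more than $(k+1)\mu n$ busy labels or $3|Z|+|U|\le2\mu n$ busy colours. In each choice of an element $x$ below, we require at most $4k^2$ expressions of the form $\pm x+\text{const}$ not to be busy. This is possible because $4k^2(k+1)\mu n<n$.

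\emph{A vertex in no assigned slot.} Its labelled neighbours are its parent and possibly one child in $S$, and they have distinct labels. Choose its label so that neither this label nor the new colours are busy.

\emph{A short slot $v_0v_1$.} The only labelled neighbour of the slot is the parent of $v_0$, with label $a$, say. Choose $f(v_0)=x$ so that the labels $x,z_1-x,\dots,z_k-x$ and the colour $a+x$ are not busy. The slot can later take the colour $z_j$ by giving $v_1$ the label $z_j-x$.

\emph{A long slot $v_0\dots v_{2k+1}$.} Define $a$ as before. Since the options lie in one class, there are $e_1,\dots,e_k$ with $2e_j=z_1-z_j$, and these elements are distinct. We shall choose $d,x,c_1,\dots,c_k\in\ZZ_n$, and we write $d_i=d+e_i$. In \emph{state $j$}, the vertex $v_0$ has label $x$, and the edges of the slot have the colours
\[
c_1,\ c_1+d_1,\ \ c_2,\ c_2+d_2,\ \ \dots,\ \ c_k,\ c_k+d_k,\ \ z_j
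\]
in this order, except that $c_j$ and $c_j+d_j$ are interchanged. This determines the label $x^j_i$ of each $v_i$. We have
\begin{equation}\label{eq:even}
x^j_{2i}=x^j_{2i-2}+d_i\quad(i\ne j),\qquad x^j_{2j}=x^j_{2j-2}-d_j .
\end{equation}
Therefore
\[
x^j_{2k+1}=z_j+2d_j-x-\sum_id_i=z_1+2d-x-\sum_id_i .
\]
So both ends of the slot have labels that do not depend on the state.

We first choose $d$ so that, in every state, $x^j_0,x^j_2,\dots,x^j_{2k}$ are distinct. By~\eqref{eq:even}, the difference of two of them is a sum of consecutive terms $\pm d_i$ with at most one minus sign. It has the form $\lambda d+\text{const}$ for an integer $\lambda$ with $|\lambda|\le k$. If $\lambda=0$, the sum is $e_{j\pm1}-e_j\ne0$. Otherwise it vanishes for at most $k$ values of $d$. Hence at most $k^4$ values of $d$ are excluded. Our choice also ensures that every $d_i$ is nonzero.

Next choose $x$ so that none of the labels $x^j_{2i}$ and $x^j_{2k+1}$, nor the colour $a+x$, is busy, and make them busy. Finally, for $i=1,\dots,k$ in turn, choose $c_i$ so that the colours $c_i$, $c_i+d_i$ and the labels $x^j_{2i-1}$, $j\in[k]$, are not busy, and make them busy. Each of these labels has the form $c_i+\text{const}$. In every state, the vertices of the slot in either side now have distinct labels. We label the two ends and leave the state open.

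At the end, let $F_0$ be the set of busy labels outside $\Lambda$, and let $C_0$ be the set of busy colours. Given $Z'$, delete it from the templates and take perfect matchings. Let each assigned slot take the option to which it is matched. Then every colour of $Z\setminus Z'$ and of the sets $J_2$ is used once, and so is every other colour of $C_0\setminus Z$. The labels lie in $F_0$ and are distinct within each side.
\end{proof}

The second lemma labels almost all of the other pieces. It is important that the error $\zeta$ may be far smaller than the proportion $\eps$ of forbidden labels and colours.

\begin{lemma}\label{lem:almost}
Let $\beta,\zeta\in(0,1)$ and $K,D\in\NN$, and put $\eps=\beta^2/32$. There is $\eta>0$ such that the following holds for large $n$. Suppose that $|S|\le\beta\zeta n/4$ and that $T-S$ has at least $\beta n$ disjoint edges. Let $F\supseteq f(S)$ be a set of at most $\eps n$ labels, and let $C$ be a set of at least $(1-\eps)n$ colours not used by $f$. Let $\cP$ be a family of pieces such that
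\begin{enumerate}[label=$(\roman*)$]
\item $|V(\cP)|\le|C|-\zeta n$, and
\item the anchor of each piece in $\cP$ has degree at most $\eta n$ or label in $\{0,\dots,D\}$.
\end{enumerate}
Then there is $\cP'\subseteq\cP$ with $|V(\cP')|\ge|V(\cP)|-\zeta n$ such that $f$ extends to a rainbow labelling of $S\cup V(\cP')$ whose new labels lie outside $F$ and whose new colours lie in $C$.
\end{lemma}

\begin{proof}
The disjoint edges show that $|A|$, $|B|$ and $|\cP|$ are all at most $(1-\beta)n$. For $v\in V(\cP)$, let $L_v$ be the set of labels $y\notin F$ such that $y+f(s)\in C$ if $v$ has a neighbour $s\in S$. There is at most one such neighbour, so $|L_v|\ge(1-2\eps)n$. Put $\theta=4\eps/\beta=\beta/8$. Implicit constants below depend only on $\beta,\zeta,K,D$.

\emph{A random labelling of each piece.} Give each top $v$ a uniformly random label from $L_v$. Let $h(c)$ be the expected number of pieces of $\cP$ in which the edge from the anchor to the top has colour $c$. Then $h$ is supported on $C$, its sum is $|\cP|$, and
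\begin{equation}\label{eq:h}
h(c)\le\frac{|\cP|}{(1-2\eps)n}\le\frac{|\cP|}{n}+3\eps\le1-\frac\beta2 .
\end{equation}
The edges inside pieces will fill the capacity that remains. Define a probability distribution by $\kappa(c)=(1-h(c))/(|C|-|\cP|)$ for $c\in C$, and $\kappa(c)=0$ otherwise. By~\eqref{eq:h},
\[
\frac{1-3\eps/\beta}{n}\le\kappa(c)\le\frac2{\beta n}\qquad(c\in C).
\]
In particular, $\min\{\kappa,1/n\}$ has total mass at least $1-\theta$. Hence every distribution $\nu$ on $\ZZ_n$ with $\nu\le2/n$ satisfies
\begin{equation}\label{eq:conv}
\sum_x\nu(x)\kappa(x+y)\le\frac{1+2\theta}{n}\qquad\text{for all }y.
\end{equation}

We label each piece downwards, so that the distribution $\nu_v$ of the label of $v$ is supported on $L_v$ and satisfies
\begin{equation}\label{eq:nu}
\nu_v\le(1+\beta)/n .
\end{equation}
This holds for the top. Let $v$ have parent $u$ in the piece, and call $(x,c)$ bad if $c-x\notin L_v$. Each $x$ and each $c$ lies in at most $2\eps n$ bad pairs. So Lemma~\ref{lem:coupling} applies to $\nu_u$ and $\kappa$, and gives a distribution $\pi_v$. If $u$ has received the label $x$, choose $c$ with probability $\pi_v(x,c)/\nu_u(x)$ and give $v$ the label $c-x$. The colour of $uv$ then has distribution exactly $\kappa$. By~\eqref{eq:conv} we have $\nu_v\le(1+4\theta)(1+2\theta)/n$, which gives~\eqref{eq:nu}. Moreover,
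\begin{equation}\label{eq:atom}
\text{given all earlier labels, a vertex takes any label with probability at most }3/(\beta n).
\end{equation}

By~\eqref{eq:nu}, each label is used in each side at most $(1-\beta)(1+\beta)\le1$ times in expectation. All colours that occur lie in $C$. Count separately the edges at anchors, the edges inside pieces and the exit edges. By $(i)$ and~\eqref{eq:h}, the expected number of uses of $c\in C$ is at most
\begin{equation}\label{eq:load}
h(c)+\frac{|V(\cP)|-|\cP|}{|C|-|\cP|}\,(1-h(c))+\frac{2|S|}{n}
\le1-\zeta(1-h(c))+\frac{\beta\zeta}{2}\le1 .
\end{equation}

\emph{Pairs of labels and colours.} The \emph{items} of a vertex $v\in V(\cP)$ are the following random variables: its label, the colour of the edge to its parent, and the colour of its exit edge if it has one. If $v$ has a neighbour $s\in S$, then its label and the colour of $vs$ form a \emph{tied pair}. Different tied pairs are disjoint. We claim that
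\begin{equation}\label{eq:pairs}
\text{two items of a piece that are not tied take two given values with probability }O(n^{-2}).
\end{equation}
Given the earlier labels, each item of $v$ is a known translate of the label of $v$. So for items of different vertices the claim follows from~\eqref{eq:atom}. If both items belong to $v$, then $v$ is not the top and one of the items is the colour of the edge to its parent. The two values then determine the labels of both $v$ and its parent, and~\eqref{eq:atom} applies again.

\emph{Rounding.} Let $b=\lceil6DK/\zeta\rceil$, and partition $\{0,\dots,n-1\}$ into intervals of size between $b$ and $2b$. Call a labelling of a piece \emph{regular} if
\begin{enumerate}[label=(\alph*)]
\item any two items with values in the same interval are tied, and
\item if the anchor has degree greater than $\eta n$, then the two items of the top have values in the same interval.
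\end{enumerate}
By~\eqref{eq:pairs}, condition (a) fails with probability $O(1/n)$. By $(ii)$, condition (b) can fail only if the label of the top is among the last $D$ elements of an interval. This has probability at most $2D/b$. A regular labelling repeats no label and no colour.

Define a hypergraph $\cH$ whose vertices are the pieces of $\cP$ and three copies of $\ZZ_n$. The copies represent labels in $A$, labels in $B$ and colours. Each regular labelling of positive probability gives an edge, consisting of the piece and the values of its items. Its weight $w$ is that probability. Edges have size at most $2K+2$. By~\eqref{eq:nu} and~\eqref{eq:load}, $w$ is a fractional matching, and
\[
w(\cH)\ge|\cP|(1-3D/b)\ge|\cP|-\zeta n/(2K).
\]
Let the three copies of each interval form a cell, and let each piece be a cell by itself. Colours have one type and all other vertices have the other. By (a), each edge has at most one vertex of each type in each cell.

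Consider two vertices in different cells. If one of them is a piece, their codegree is $O(1/n)$ by~\eqref{eq:atom}. Otherwise, pairs of items that are not tied contribute $O(1/n)$ in total, by~\eqref{eq:pairs}. A tied pair can contribute only if the two vertices are a label $y$ in a given side and a colour $c$. The corresponding $s\in S$ lies in the other side and has label $c-y$, so it is unique. Each neighbour of $s$ contributes at most $2/n$. If $s$ has degree at most $\eta n$, this totals at most $2\eta$. If not, the children of $s$ contribute nothing, by (b). Thus the codegree is at most $3\eta$ for large $n$.

For small enough $\eta$, Lemma~\ref{lem:round} applies with cells of size at most $6b$ and $\xi=\zeta/(8K)$. Since $\cH$ has at most $4n$ vertices, we obtain a matching that covers all but at most $\zeta n/K$ pieces. Its edges give the required extension.
\end{proof}

We now combine the two lemmas.

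\begin{proof}[Proof of Theorem~\ref{thm:cyclic}]
We may assume that $\gamma\le1$. Set
\[
\beta=\frac{\gamma}{20k+20},\quad \eps=\frac{\beta^2}{32},\quad \mu=\frac{\eps}{10k^3},\quad \rho=\frac{\beta\mu}{50},\quad \tau=\frac{\rho^4}{50},\quad \zeta=\frac{\beta\tau}{10},\quad \delta=\frac{\beta\zeta}{4},
\]
and $K=\lceil5/\delta\rceil$. Let $\eta_0=1$. For $0\le j<\lceil1/\zeta\rceil$, let $\eta_{j+1}\in(0,\eta_j)$ be small enough for Lemma~\ref{lem:almost} with $D=D_j:=\lceil8/\eta_j\rceil$. Let $n$ be large in terms of all these constants.

Delete a leaf $v^*$ of $T$, and root the resulting $n$-vertex tree $T^*$ at the neighbour of $v^*$. Fact~\ref{fact:sep} gives a $K$-separator $S$ of $T^*$ with $|S|\le\delta n$. Fact~\ref{fact:slots} gives $2\beta n$ disjoint slots, of which at most $2|S|$ are not clean. Fix at least $\beta n$ disjoint clean slots.

By averaging, there is $j<\lceil1/\zeta\rceil$ such that the pieces whose anchors have degree in $(\eta_{j+1}n,\eta_jn]$ contain at most $\zeta n$ vertices in total. Call these pieces \emph{exceptional}. At most $2/\eta_j$ vertices have degree greater than $\eta_jn$. By Fact~\ref{fact:hubs}, there is a rainbow labelling $f$ of $S$ that gives all such vertices of $S$ labels in $\{0,\dots,D_j\}$. Take $\Lambda$ and $Z$ from Lemma~\ref{lem:res}, avoiding the labels and the colours of $f$, respectively.

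\emph{The absorbing structure.} Call a piece $P$ \emph{rich} if it contains at least $\beta|V(P)|/2$ of our slots. The other pieces contain at most $\beta n/2$ slots, so the rich pieces have at least $\beta n/2$ vertices. Choose disjoint families $\cA$ and $\cR$ of rich pieces with
\[
\mu n/4\le|V(\cA)|\le\mu n/2,\qquad \tau n\le t:=|V(\cR)|\le\tau n+K .
\]
Then $\cA$ contains at least $\beta\mu n/8\ge3|Z|$ slots, and $\cR$ contains at least $5\zeta n$ slots. If $n$ is odd, let $t_Q=t$ for the only class. If $n$ is even, let $t_{\rm odd}=\lfloor t/2\rfloor$ and $t_{\rm even}=\lceil t/2\rceil$.

Apply Lemma~\ref{lem:absorb} to obtain $F_0$ and $C_0$ for $U=S\cup V(\cA)$. Put $F=F_0\cup\Lambda$ and $C=\ZZ_n\setminus C_0$, so that $|F|\le\eps n$ and $|C|\ge(1-\eps)n$. The conclusion of that lemma shows that $T[U]$ has $|C_0|-t$ edges. Hence
\begin{equation}\label{eq:count}
\text{exactly }|C|+t\text{ edges of }T\text{ do not lie in }T[U].
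\end{equation}

\emph{Most of the tree.} Let $\cP_0$ be the family of pieces outside $\cA\cup\cR$. The edges in~\eqref{eq:count} are the edge at $v^*$, the edges from vertices of $V(\cP_0)\cup V(\cR)$ to their parents, and at most $\delta n$ exit edges. Thus
\[
|V(\cP_0)|\le|C|\le|V(\cP_0)|+\delta n+1 .
\]
Remove the exceptional pieces from $\cP_0$, and then further pieces, until between $\zeta n$ and $\zeta n+K$ vertices have been removed. Lemma~\ref{lem:almost}, with $D_j$ and $\eta_{j+1}$, applies to the remaining family. Extend $f$ accordingly. The set $C'$ of colours of $C$ that are still unused satisfies
\[
|C'|\le2\zeta n+K+\delta n+1\le3\zeta n .
\]

Let $V'$ be the set of unlabelled vertices outside $U$. It consists of $v^*$ and of whole pieces, including those of $\cR$. By~\eqref{eq:count}, exactly $t+|C'|$ edges meet $V'$. In particular $|V'|\le2t$. Assign the colours of $C'$ to the first edges of different slots in $\cR$, and call these edges \emph{prescribed}. We shall give the other $t$ edges distinct colours from $Z$, with $t_Q$ of them in each class $Q$.

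\emph{Parities.} If $n$ is even, we first decide the parity of the label of each vertex of $V'$. The $t$ edges consist of the edge at $v^*$, at most $\delta n$ exit edges, and the remaining edges, which we call \emph{free}. Choose parities for the colours of the free edges. Working downwards, these and the prescribed colours determine the parities of the labels on $V'\setminus\{v^*\}$, and hence those of the colours of the exit edges.

Let $g$ count the odd colours on these free and exit edges. If all free edges are even, then $g\le\delta n$. If all are odd, then $g\ge t-\delta n-1$. Changing one free edge changes $g$ by at most $2$, because a piece has at most one exit edge. So some choice gives $g\in\{t_{\rm odd}-1,t_{\rm odd}\}$. We then choose the parity of the label of $v^*$ so that exactly $t_{\rm odd}$ of the $t$ edges are odd.

\emph{Completing the labelling.} We label $V'$ downwards from $\Lambda$, using the chosen parities if $n$ is even. A vertex in no prescribed edge has one or two labelled neighbours, with distinct labels. We give it an unused label from $\Lambda$ such that the new colours are unused elements of $Z$.

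For a prescribed edge $vv'$ of colour $c$, where $v$ is the parent of $v'$, we label both ends at once. As the slot is clean, their only labelled neighbour is the parent of $v$, with label $a$, say. We choose $y$ such that $y$ and $c-y$ are unused elements of $\Lambda$ and $y+a$ is an unused element of $Z$. Then we put $f(v)=y$ and $f(v')=c-y$.

In either case Lemma~\ref{lem:res} offers at least $\rho^4n/5$ candidates in the required class. Earlier choices exclude at most $2|V'|+2t\le6t<\rho^4n/5$ of them, so the process succeeds.

The edges outside $T[U]$ now use every colour of $C\cup Z'$ exactly once, for some $Z'\subseteq Z$ with $|Z'\cap Q|=t_Q$ for all $Q$. They meet $U$ only in $S$. Lemma~\ref{lem:absorb} labels the rest of $U$ so that $T[U]$ has exactly the colours $C_0\setminus Z'$. The labels on $U$ lie in $F_0$, those on $V'$ lie in $\Lambda$, and all others lie outside $F_0\cup\Lambda$. We have therefore obtained a rainbow labelling of $T$.
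\end{proof}

\section{Proof of Theorem~\ref{thm:stars}}\label{sec:stars}

A vertex of $A$ with label $0$ can use a colour $c$ on a leaf whenever the label $c$ is free in $B$. We therefore label the core so that each of its labels in $B$ is also one of its colours.

\begin{proof}[Proof of Theorem~\ref{thm:stars}]
Put $w=|W|$. By symmetry, assume that $u\in W\cap A$ is adjacent to at least half of the $n-w+1$ outer leaves, and hence to at least $w$ of them. Root $T[W]$ at $u$, and set $f(u)=0$.

We first work in the integers. List the children of $u$ in $W$ and the vertices of $(W\cap A)\setminus\{u\}$ as $x_0,x_1,\dots$, in order of nondecreasing depth. Put $f(x_j)=(w+1)^j$. If $x_j\in A$ has parent $y_0$ and children $y_1,\dots,y_r$ in $W$, put
\[
f(y_i)=f(y_0)+i(w+1)^j\qquad(1\le i\le r).
\]
Induction on the depth gives $f(y_0)<(w+1)^j$. So, for $0\le i\le r$, the colour of $x_jy_i$ written in base $w+1$ has leading digit $i+1$ in position $j$. If $x_j$ is a child of $u$, then $ux_j$ has colour $(w+1)^j$. Hence all colours are distinct, as are the labels in $A$.

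The label of a child $x_j$ of $u$ is the colour of $ux_j$. The label of $y_i$ above, for $i\ge1$, is the colour of $x_jy_{i-1}$. Thus the labels in $B$ are the colours of distinct edges. All labels and colours are nonnegative and less than $(w+1)^w\le n$, so $f$ is a rainbow labelling of $W$ in $\ZZ_n$.

There are as many unused colours as outer leaves. Suppose that some $v\in W\cap B$ has outer leaves. At most $w$ colours $c$ satisfy $c-f(v)\in f(W\cap A)$, and $u$ has at least $w$ outer leaves. So we can choose distinct unused colours $c$, not of this kind, for the outer leaves of $v$, and give those leaves the labels $c-f(v)$. Finally, use the remaining colours as the labels of the outer leaves of $u$. None of them lies in $f(W\cap B)$, since that set consists of used colours.
\end{proof}

\section{Proof of Theorem~\ref{thm:split}}\label{sec:split}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
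Let $a$ and $b$ be the numbers of outer leaves in $A$ and $B$, so $a+b\ge19n/20$. We choose a graph $G$ on $[q]$ as follows.
\begin{itemize}
\item If $b\ge\lceil n/2\rceil$, let $q=2$ and let $G$ be an edge.
\item Otherwise, if $a\ge\lceil n/2\rceil$, let $q=2$ and let $G$ have no edge.
\item Otherwise $a,b\ge9n/20\ge2\lceil n/5\rceil$. Let $q=5$ and let $G$ be a $5$-cycle.
\end{itemize}
Write $n=m_1+\dots+m_q$ with summands as equal as possible, so that $n/6\le m_i<n$. Partition $X$ into sets $X_i$ and $Y$ into sets $Y_i$ with $|X_i|=|Y_i|=m_i$. Put
\[
Y_i^*=\bigcup_{j:\ ij\in E(G)}Y_j,\qquad X_i^*=\bigcup_{j\ne i:\ ij\notin E(G)}X_j .
\]
The complete bipartite graphs on $(X_i,Y_i)$, $(X_i,Y_i^*)$ and $(X_i^*,Y_i)$, for $i\in[q]$, partition the edges of $K_{n,n}$.

In each of the three cases, $|X_i^*|\le a$ and $|Y_i^*|\le b$. Let $T_i$ be the trimming obtained by deleting $|X_i^*|$ leaves from $A$ and $|Y_i^*|$ leaves from $B$. It has $m_i$ edges. By assumption, it has a decomposition $\varphi_1,\dots,\varphi_{m_i}$ on $(X_i,Y_i)$ that is balanced on $W$.

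Form a bipartite multigraph on $[m_i]$ and $X_i$. For each $t\in[m_i]$ and each deleted leaf $v\in B$, with neighbour $u\in W$, it has an edge $e_{t,v}$ from $t$ to $\varphi_t(u)$. Since the decomposition is balanced on $W$, this multigraph is $|Y_i^*|$-regular. By K\H onig's theorem, its edges can be partitioned into perfect matchings $M_y$, $y\in Y_i^*$. Put $\varphi_t(v)=y$ when $e_{t,v}\in M_y$. Each embedding then uses every vertex of $Y_i^*$ once, and every edge between $X_i$ and $Y_i^*$ is used once. In the same way, embed the deleted leaves of $A$ into $X_i^*$, using every edge between $X_i^*$ and $Y_i$ once.

Doing this for every $i$ gives a decomposition for $T$. In the $i$th group of embeddings, each vertex of $W$ runs through $X_i$ or through $Y_i$, according to its side. So the decomposition is balanced on $W$.
\end{proof}

\section{Concluding remarks}

We have proved Conjecture~\ref{conj} for all large $n$. Our argument says nothing about small $n$, and we have not estimated $n_0$. It also leaves open the conjecture of Graham and H\"aggkvist for arbitrary regular hosts, since we rely on the symmetry and the block structure of $K_{n,n}$.

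For trees with $o(n)$ non-leaves, the decomposition we obtain need not be cyclic. It is natural to ask whether these trees also have rainbow labellings in $\ZZ_n$. This would be the bipartite analogue of the cyclic form of Ringel's conjecture proved in~\cite{MPS}.

The group in Theorem~\ref{thm:cyclic} cannot be replaced by an arbitrary abelian group of order $n$. For $r\ge2$, the elements of $\ZZ_2^r$ sum to zero. If a path with $2^r$ edges used each of them once as a colour, then its two ends, which lie in the same side, would have equal labels. It would be interesting to determine which pairs of a large tree and a group admit a rainbow labelling.

\begin{thebibliography}{99}

\bibitem{CLM} M. C\'amara, A. Llad\'o and J. Moragas, \emph{On a conjecture of Graham and H\"aggkvist with the polynomial method}, European J. Combin. \textbf{30} (2009), 1585--1592.

\bibitem{CCG} P. Chalise, A. Clark and E. K. Gnang, \emph{Every tree on $n$ edges decomposes $K_{nx,nx}$ and $K_{2nx+1}$}, arXiv preprint (2024).

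\bibitem{DL} M. Drmota and A. Llad\'o, \emph{Almost every tree with $m$ edges decomposes $K_{2m,2m}$}, Combin. Probab. Comput. \textbf{23} (2014), 50--65.

\bibitem{Hag} R. H\"aggkvist, \emph{Decompositions of complete bipartite graphs}, Surveys in Combinatorics 1989, London Math. Soc. Lecture Note Ser. 141, 115--147.

\bibitem{HKMP} J. Han, Y. Kohayakawa, P. Morris and Y. Person, \emph{Finding any given 2-factor in sparse pseudorandom graphs efficiently}, arXiv:1902.06164 (2019).

\bibitem{JKKO} F. Joos, J. Kim, D. K\"uhn and D. Osthus, \emph{Optimal packings of bounded degree trees}, J. Eur. Math. Soc. \textbf{21} (2019), 3573--3647.

\bibitem{Kahn} J. Kahn, \emph{A linear programming perspective on the Frankl--R\"odl--Pippenger theorem}, Random Structures Algorithms \textbf{8} (1996), 149--157.

\bibitem{KK} J. Kahn and P. M. Kayll, \emph{Fractional v.\ integral covers in hypergraphs of bounded edge size}, J. Combin. Theory Ser. A \textbf{78} (1997), 199--235.

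\bibitem{KS} P. Keevash and K. Staden, \emph{Ringel's tree packing conjecture in quasirandom graphs}, J. Eur. Math. Soc. \textbf{27} (2025).

\bibitem{LPW} S. Letzter, A. Pokrovskiy and E. Williams, \emph{On the gracesize of trees}, arXiv:2511.11331 (2025).

\bibitem{LL} A. Llad\'o and S. C. L\'opez, \emph{Edge-decompositions of $K_{n,n}$ into isomorphic copies of a given tree}, J. Graph Theory \textbf{48} (2005), 1--18.

\bibitem{McD} C. McDiarmid, \emph{On the method of bounded differences}, Surveys in Combinatorics 1989, London Math. Soc. Lecture Note Ser. 141, 148--188.

\bibitem{Mont} R. Montgomery, \emph{Spanning trees in random graphs}, Adv. Math. \textbf{356} (2019), 106793.

\bibitem{MPS} R. Montgomery, A. Pokrovskiy and B. Sudakov, \emph{A proof of Ringel's conjecture}, Geom. Funct. Anal. \textbf{31} (2021), 663--720.

\bibitem{MP} A. M\"uyesser and A. Pokrovskiy, \emph{On the Graham--Sloane harmonious labelling conjecture}, arXiv preprint (2025).

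\bibitem{Ringel} G. Ringel, \emph{Problem 25}, Theory of Graphs and its Applications (Smolenice, 1963), Prague, 1964.

\bibitem{RRS} V. R\"odl, A. Ruci\'nski and E. Szemer\'edi, \emph{A Dirac-type theorem for 3-uniform hypergraphs}, Combin. Probab. Comput. \textbf{15} (2006), 229--251.

\bibitem{Rosa} A. Rosa, \emph{On certain valuations of the vertices of a graph}, Theory of Graphs (Rome, 1966), Gordon and Breach, 1967, 349--355.

\end{thebibliography}

\end{document}
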